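\documentclass[oneside,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb, euscript, hyperref}

\newcommand{\acat}{\EuScript{A}}
\newcommand{\bcat}{\EuScript{B}}
\newcommand{\ccat}{\EuScript{C}}
\newcommand{\dcat}{\EuScript{D}}
\newcommand{\jcat}{\EuScript{J}}
\newcommand{\Sp}{\EuScript{S}p}
\newcommand{\Syn}{\EuScript{S}yn}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Gl}{Glue}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
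\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\calclayout

\begin{document}
\title{The range of validity of Goerss-Hopkins theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Adams-type homology theories $E$ for which every commutative comodule algebra with vanishing Goerss-Hopkins obstructions is the homology of a commutative ring spectrum. This holds if and only if some finite spectrum of full support has $E$-nilpotent $E$-localization, and if and only if every $E$-local spectrum is $E$-nilpotent complete. In particular, it fails for $H\FF_p$, $BP$ and $MU$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $E$ be an Adams-type homology theory and $A$ a commutative algebra in $E_*E$-comodules. The theory of Goerss and Hopkins \cite{GH04, GH} provides classes
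\[
\theta_n \in \Ext^{n+2,n}(\mathbb{L}^{\EE_\infty}_{A/E_*}, A), \qquad n \geq 1,
\]
which obstruct the existence of an $\EE_\infty$-ring spectrum $R$ with $E_*R \cong A$. The class $\theta_n$ is defined once a potential $(n-1)$-stage for $A$ has been chosen, and it is zero exactly when this stage extends to a potential $n$-stage. We call $A$ \emph{unobstructed} if the successive choices can be made so that every $\theta_n$ is zero.

The homology of an $\EE_\infty$-ring is unobstructed. The converse is the Goerss-Hopkins realization theorem, which was originally stated for every Adams-type $E$. Pstr\k{a}gowski and VanKoughnett observed that the passage from an infinite tower of stages to a spectrum had not been justified \cite[6.11]{PV}. They proved the theorem assuming that Postnikov towers converge in $E$-based synthetic spectra, verified this assumption for Morava $E$-theory, and showed that it fails for $H\FF_p$ \cite[6.6, 7.4, 8.8]{PV}. This left open whether the realization theorem itself can fail, and for which $E$ it holds. In this paper we answer both questions.

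\subsection{Existence of realizations}

Recall that a spectrum is \emph{$E$-nilpotent} if it lies in the thick subcategory generated by the spectra $E \otimes X$.

\begin{defin}
We say that $E$ is \emph{locally descendable} if there is a finite spectrum $P$ such that $E \otimes P$ is Bousfield equivalent to $E$ and $L_E P$ is $E$-nilpotent.
\end{defin}

Write $\mathcal{M}_n$ for the $\infty$-category of potential $n$-stages of \cite[4.1]{PV}, formed in $E$-based synthetic spectra. Our main result is the following.

\begin{thm}[\ref{thm:convergence}, \ref{thm:converse}]
\label{thm:main}
For an Adams-type homology theory $E$, the following are equivalent.
\begin{enumerate}
\item Every unobstructed commutative comodule algebra is isomorphic to $E_*R$ for an $\EE_\infty$-ring spectrum $R$.
\item Every unobstructed commutative comodule algebra is isomorphic to $E_*R$ for an $\EE_1$-ring spectrum $R$.
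\item The Goerss-Hopkins tower converges; that is, $\Sp_E \to \varprojlim \mathcal{M}_n$ is an equivalence.
\item Every $E$-local spectrum is $E$-nilpotent complete.
\item $E$ is locally descendable.
\end{enumerate}
\end{thm}

In one direction, this extends \cite[Theorem 1.2]{PV} from Morava $E$-theory to every locally descendable theory, for $\EE_k$-algebras with any $1 \leq k \leq \infty$. No vanishing line on an $E_2$-page is needed. In the other direction, it says that no further extension is possible. For every other $E$ there is an unobstructed commutative algebra which is not the homology of even an associative ring spectrum.

The criterion is easy to check in the standard cases.

\begin{thm}[\ref{thm:examples}]
The realization theorem holds for the Morava $K$-theories of finite height at odd primes. It holds for a $p$-local Landweber exact theory if and only if the theory has finite height. It fails for every complex orientable Adams-type theory with $H\FF_p \otimes E \neq 0$ for some prime $p$, in particular for $H\FF_p$, $BP$ and $MU$.
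\end{thm}

We should say what is not claimed. Our counterexamples are in general algebras of very large cardinality, and we prove that their obstruction \emph{classes} can be made to vanish, not that the obstruction \emph{groups} are zero. The groups do vanish in the simplest counterexample, which is for $H\QQ \times H\FF_p$, see Example \ref{ex:split}. We do not decide whether the conditions of Theorem \ref{thm:main} imply Postnikov completeness of synthetic spectra, or for which $E$ all unobstructed comodules without a multiplication are realizable.

\subsection{Outline of the argument}

The implication from (5) to (3) is a short descent argument. The main work is in deducing (5) from (2).

In $\dcat = \varprojlim \mathcal{M}_n$ one can add up infinitely many maps of increasing Adams filtration. Given a sequence $g_n$ of such maps, this produces a morphism $f \colon Y \to \one$ in $\dcat$ which is surjective on homology and is annihilated by every $g_n$. If $Y$ were a spectrum, a lift of $1$ to $E_*Y$ would be carried by a finite spectrum, and we would obtain a uniform vanishing statement. The difficulty is that (2) only provides a spectrum with the correct homology, and homology does not see maps of positive filtration.

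We get around this in two steps. First, additive functors preserve annihilation by maps out of connective spectra, and additivity can be checked on homology. Thus the relevant property of $f$ is forced by the homology of a suitable diagram. Second, any finite diagram of algebras can be encoded in a single algebra with many idempotents. Finally, a construction of Jeff Smith converts the resulting uniform vanishing into local descendability.

\subsection{Related work}

We work throughout in the framework of \cite{PV}, which rests on the synthetic spectra of \cite{Pst}. Other accounts of Goerss-Hopkins theory are due to Mazel-Gee \cite{MG}, Barkan \cite{Bar}, and Balderrama and Pstr\k{a}gowski \cite{BP1, BP2}. In \cite[\S 9.4]{BP1}, the Postnikov completion of synthetic spectra is described in terms of coalgebras, and Morava $E$-theory is recorded as a case where it agrees with hypercomplete synthetic spectra.

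The link between nilpotence of $L_E X$ and convergence of the Adams spectral sequence goes back to Bousfield \cite[\S 6]{Bou}, and the link between nilpotence and descent was developed by Mathew \cite{Mat}. When the unit is compact, descent implies descendability \cite[5.20]{Aok}. The unit of $\Sp_E$ need not be compact, which is why the finite spectrum $P$ appears in our criterion.

The use of infinite sums of classes of growing filtration is taken from Burklund's example \cite[8.8]{PV}. The idempotents of Section \ref{sec:descendability} are Smith's \cite[Appendix C]{Rav}. The use of increasing cardinals in Section \ref{sec:encoding} is in the spirit of Kuratowski's free set theorem, and of Pierce's Boolean rings of large global dimension \cite{Pie}.

\subsection{Notation and conventions}

We fix an Adams-type homology theory $E$ in the sense of \cite[6.1]{PV}. In particular, $E$ is homotopy commutative, and every element of $E_*X$ is in the image of $E_*Q \to E_*X$ for a map $Q \to X$ from a \emph{finite projective} spectrum, that is, a finite spectrum with $E_*Q$ projective over $E_*$.

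We write $S$ for the sphere, $\iota \colon I \to S$ for the fibre of the unit of $E$, and $W^\vee$ for the dual of a finite spectrum $W$. Mapping spaces are denoted by $\map$, mapping spectra by $\hom$, and $\Alg$ stands for $\EE_1$-algebras. An idempotent in a comodule algebra is \emph{invariant} if it has degree zero and is a primitive for the coaction.

A map of spectra is \emph{phantom} if its restriction along every map from a finite spectrum is null. Phantom maps are stable under tensoring with any spectrum, and a composite of two of them is null \cite{CS}.

\section{The limit of the Goerss-Hopkins tower}

In this section we describe $\varprojlim \mathcal{M}_n$ as a stable $\infty$-category with a homology functor, and we compare it with spectra.

Let $\Syn$ be the $\infty$-category of connective, hypercomplete synthetic spectra based on $E$. We use the following facts from \cite[3.11, \S 6]{PV}. It is a graded symmetric monoidal, separated Grothendieck prestable $\infty$-category whose heart is the category of comodules. There is a map $\tau \colon \Sigma \one[-1] \to \one$ with cofibre $\one_{\leq 0}$, and modules over $\one_{\leq 0}$ form the connective derived $\infty$-category of comodules. An object $X$ is \emph{periodic} if $\pi_* X \cong (\pi_0 X)[\tau]$. The periodic objects form the symmetric monoidal $\infty$-category $\Sp_E$, with $\pi_0$ corresponding to $E$-homology.

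Let $\ccat = \varprojlim \tau_{\leq n} \Syn$ be the Postnikov completion. It is a complete Grothendieck prestable $\infty$-category, and $\Syn \to \ccat$ preserves colimits and finite limits and is an equivalence on $n$-truncated objects \cite[\S C.3.6]{SAG}. The grading and the tensor product pass to the limit.

\begin{defin}
We let $\dcat \subseteq \ccat$ be the full subcategory of periodic objects. For $X \in \dcat$, we write $E_*X$ for the comodule $\pi_0 X$.
\end{defin}

By \cite[2.22]{PV}, $\dcat$ is equivalent to the smashing localization of $\Sp(\ccat)$ which inverts $\tau$. It is therefore stable and presentably symmetric monoidal. The functor $E_*$ is lax symmetric monoidal and conservative, preserves filtered colimits, and takes cofibre sequences to long exact sequences.

A potential $n$-stage is the same as an object with homotopy $(\pi_0 X)[\tau]/\tau^{n+1}$, and the functors in the tower are the truncations \cite[4.5, 4.6]{PV}. Hence
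\[
\dcat \simeq \varprojlim \mathcal{M}_n \qquad \text{and} \qquad \Alg_{\EE_k}(\dcat) \simeq \varprojlim \Alg_{\EE_k}(\mathcal{M}_n).
\]
In particular, \emph{a commutative comodule algebra is unobstructed if and only if it is isomorphic to $E_*B$ for some $B \in \CAlg(\dcat)$}.

The composite $F \colon \Sp \to \Sp_E \to \dcat$ is symmetric monoidal, cocontinuous and preserves homology. Its right adjoint $G = \hom(\one, -)$ takes values in $\Sp_E$. We often leave $F$ out of the notation and regard spectra as objects of $\dcat$.

\begin{lemma}
\label{lem:kunneth}
Let $X, X' \in \dcat$.
\begin{enumerate}
\item If $E_*X$ is flat over $E_*$, then $E_*(X \otimes X') \cong E_*X \otimes_{E_*} E_*X'$.
\item There is a natural isomorphism $\pi_* G(E \otimes X) \cong E_*X$. In particular, $G(E \otimes -)$ is conservative and preserves colimits.
\end{enumerate}
\end{lemma}

\begin{proof}
Form the tensor product $X \otimes X'$ in $\ccat$. The cofibre of $\tau$ on it is $\pi_0 X \otimes_{\one_{\leq 0}} \pi_0 X'$. Resolving one factor by sums of homologies of finite projective spectra, we see that its homotopy objects are $\mathrm{Tor}^{E_*}_*(E_*X, E_*X')$. Under the flatness assumption it is discrete, so that $X \otimes X'$ is periodic by \cite[2.16]{PV}. This proves (1).

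By (1), the homology of $Z = E \otimes X$ is isomorphic to the extended comodule on $E_*X$, and each $\pi_n Z$ is a shift of it. Thus $\pi_j \map(\one, \Sigma^m \pi_n Z) = \Ext^{m-j}(E_*, \pi_n Z)$ vanishes for $j \neq m$. Since $Z$ is the limit of its Postnikov tower, $[\one, Z] \cong \Hom_{E_*E}(E_*, E_*Z) \cong E_0 X$. The other degrees follow by suspending.
\end{proof}

A \emph{ghost} is a morphism of $\dcat$ which is zero on homology. By Lemma \ref{lem:kunneth}, $\iota \otimes X$ is a ghost for every $X$.

\begin{lemma}
\label{lem:ghosts}
\begin{enumerate}
\item A tower of ghosts in $\dcat$ has zero limit.
\item Suppose that for each $n \geq 1$ we are given a map $z_n \colon \one \to Z_n$ which factors through a composite of $n$ ghosts into $Z_n$. Then there is a ghost $z \colon \one \to \bigoplus_n Z_n$ with components $z_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Viewed in $\ccat$, a ghost $X \to X'$ is zero on every $\pi_m$, so that $\tau_{\geq m} X \to \tau_{\geq m} X'$ lifts to $\tau_{\geq m+1} X'$. Hence a composite of $n$ ghosts lifts to the $n$-connective cover of its target.

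For (1), the tower of $m$-truncations is therefore pro-zero for each $m$, and we conclude by completeness of $\ccat$. For (2), lift $z_n$ to $\tau_{\geq n} Z_n$. The map $\bigoplus_n \tau_{\geq n} Z_n \to \prod_n \tau_{\geq n} Z_n$ is an equivalence in $\ccat$, since the source is the limit of its truncations and each truncation involves finitely many summands. The lifts thus assemble to a map into $\bigoplus_n \tau_{\geq n} Z_n$, which we compose with the map to $\bigoplus_n Z_n$. The result is zero on $\pi_0$.
\end{proof}

We call an object of $\dcat$ \emph{nilpotent} if it is in the thick subcategory generated by the objects $E \otimes X$. Nilpotent objects form a tensor ideal, and $X$ is nilpotent if $\iota^{\otimes n} \otimes X$ is null for some $n$.

\begin{lemma}
\label{lem:adjunction}
\begin{enumerate}
\item The unit of $F \dashv G$ is an equivalence on $E$-nilpotent spectra, and the counit is an equivalence on nilpotent objects of $\dcat$.
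\item For a spectrum $X$, the unit $X \to GFX$ is the $E$-nilpotent completion.
\item For a spectrum $X$, the object $FX$ is nilpotent if and only if $L_E X$ is $E$-nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
The unit $E \otimes X \to GF(E \otimes X)$ is a transformation of cocontinuous functors of $X$, and it is an equivalence for $X = S$ by the proof of Lemma \ref{lem:kunneth}. This proves the first half of (1). It also identifies the image of the counit $FGZ \to Z$ under $G(E \otimes -)$ with the canonical map $E \otimes GZ \to G(E \otimes Z)$. For $Z = E \otimes Z'$ the latter is an equivalence, because $G(E \otimes -)$ preserves colimits. As $G(E \otimes -)$ is conservative, the second half follows.

Let $X_n = \cofib(I^{\otimes n} \otimes X \to X)$. By Lemma \ref{lem:ghosts}, $FX \simeq \varprojlim FX_n$. Each $X_n$ is $E$-nilpotent, so $GFX \simeq \varprojlim X_n$, which is (2).

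If $L_E X$ is $E$-nilpotent, then $FX \simeq FL_E X$ is nilpotent. Conversely, $G(E \otimes Z)$ is a retract of $E \otimes G(E \otimes Z)$, so $G$ preserves nilpotent objects. If $FX$ is nilpotent, then (1) and the triangle identity show that $X \to GFX$ is a homology isomorphism. Thus $L_E X \simeq GFX$ is $E$-nilpotent.
\end{proof}

It follows that condition (4) of Theorem \ref{thm:main} holds if and only if $F$ is fully faithful on $\Sp_E$.

\section{Convergence}

In this section we prove the positive half of the main theorem.

\begin{thm}
\label{thm:convergence}
If $E$ is locally descendable, then $F \colon \Sp_E \to \dcat$ is a symmetric monoidal equivalence. Consequently, conditions (1) to (4) of Theorem \ref{thm:main} hold.
\end{thm}

\begin{proof}
Let $P$ be as in the definition. We first claim that $P \otimes -$ is conservative on $\dcat$. If $P \otimes Z = 0$, then the spectrum $M = G(E \otimes Z)$ satisfies $P \otimes M = 0$. As $E \otimes P$ is Bousfield equivalent to $E$, we get $E \otimes M = 0$. Since $M$ is a retract of $E \otimes M$, it vanishes, and so does $Z$.

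For any $X \in \dcat$, the object $P \otimes X$ is nilpotent. The counit at $P \otimes X$ is therefore an equivalence, and it is obtained by tensoring the counit at $X$ with $P$. By the claim, the counit is always an equivalence. Since $F$ is conservative on $\Sp_E$, it is an equivalence, which is (3).

Condition (4) follows from Lemma \ref{lem:adjunction}. If $B \in \CAlg(\dcat)$, then $GB$ is an $\EE_\infty$-ring with homology $E_*B$, which gives (1) and (2).
\end{proof}

\begin{cor}
Let $E$ be locally descendable and $1 \leq k \leq \infty$. Then
\[
\Alg_{\EE_k}(\Sp_E) \simeq \varprojlim \Alg_{\EE_k}(\mathcal{M}_n).
\]
In particular, a comodule algebra, commutative if $k \geq 2$, is the homology of an $\EE_k$-ring if and only if the obstructions of \cite[5.4]{PV} can be made to vanish.
\end{cor}

The same argument shows that each of conditions (1) and (3) of Theorem \ref{thm:main} implies (2). The rest of the paper shows that each of (2) and (4) implies (5).

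\section{Idempotents}

In this section we show that quotients by invariant idempotents lift from comodules to $\dcat$. This already gives the first counterexamples.

\begin{lemma}
\label{lem:lift}
Let $R \in \Alg(\dcat)$ have commutative homology. Every invariant idempotent $e \in E_0R$ is detected by a map $\one \to R$.
\end{lemma}

\begin{proof}
View $R$ as an algebra in $\ccat$ and put $\Gamma_n = [\one, R_{\leq n}]$. By the Milnor sequence, it suffices to lift $e \in \Gamma_0$ to a compatible sequence of idempotents $e_n \in \Gamma_n$. The map $R_{\leq n} \to R_{\leq n-1}$ is a square-zero extension \cite[7.4.1.28]{HA}. Hence the boundary map $\partial \colon \Gamma_{n-1} \to [\one, \Sigma^{n+1} \pi_n R]$ is a derivation, and the kernel of $\Gamma_n \to \Gamma_{n-1}$ squares to zero.

The left and right actions of $e$ on $\pi_n R$ agree, so $\partial e_{n-1} = 2e\, \partial e_{n-1}$. Since $(1-2e)^2 = 1$, we get $\partial e_{n-1} = 0$. If $y \in \Gamma_n$ lifts $e_{n-1}$, we can take $e_n = 3y^2 - 2y^3$.
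\end{proof}

\begin{lemma}
\label{lem:quotient}
Let $K$ be a poset with least element $0$, let $R \colon K \to \Alg(\dcat)$ be a diagram with commutative homology, and let $\{e_i\}$ be a set of invariant idempotents in $E_0 R(0)$. There is a map of diagrams $R \to R/(e_i)$ which induces, at each vertex, the quotient of homology by the ideal generated by the $e_i$. Any map of diagrams $R \to R'$ which sends the $e_i$ to zero in homology factors through it.
\end{lemma}

\begin{proof}
Choose $s_i \colon \one \to R(0)$ detecting $1 - e_i$. Let $R/(e_i)$ be obtained by inverting the $s_i$ at each vertex, that is, by pushing out along copies of the map of $\EE_1$-algebras $S[x] \to S[x^{\pm 1}]$. If $R \to R'$ kills the $e_i$ in homology, then the $s_i$ are units in $R'$, and the factorization follows.

To compute homology, we may pass to a filtered colimit and use induction, so that there is one vertex and one element $s$, detecting $1-e$. Left $R[s^{-1}]$-modules are the left $R$-modules on which $s$ acts invertibly, and $R[s^{-1}]$ is the reflection of $R$ onto these. Let $T$ be the telescope of right multiplication by $s$ on $R$. Its homology is $E_*R/(e)$, so $s$ acts invertibly on it from the left. If $s$ acts invertibly on $M$, then $\map_R(T, M) \simeq \map_R(R, M)$. Hence $T \simeq R[s^{-1}]$.
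\end{proof}

\begin{prop}
\label{prop:connected}
Assume condition (2) or condition (4) of Theorem \ref{thm:main}. Then for every prime $p$, the only invariant idempotents of $(E_*)_{(p)}$ are $0$ and $1$.
\end{prop}

\begin{proof}
Any other invariant idempotent splits $E_{(p)}$ as a product $E' \times E''$ of non-zero ring spectra, and invariance gives $E' \otimes E'' = 0$. By the nilpotence theorem \cite[Theorem 3]{HS}, there are $0 \leq i, j \leq \infty$ with $K(i) \otimes E' \neq 0$ and $K(j) \otimes E'' \neq 0$. The K\"unneth formula shows that $i \neq j$, and we may assume that $i < j$.

Lift the idempotent by Lemma \ref{lem:lift}. Inverting the lift and its complement splits the commutative algebra $F(S_{(p)})$ as a product $B' \times B''$ with $E_*B'' = E''_*$. Thus $E''_*$ is unobstructed, and under (2) it is the homology of a ring spectrum $R$. The same is true under (4): the counit is then an equivalence on the image of $F$, hence on the retract $B''$, and we take $R = GB''$.

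Now $E' \otimes R = 0$, and $S \to R$ is an $E''$-equivalence. Since $K(i) \otimes E'$ and $K(j) \otimes E''$ are non-zero sums of shifts of $K(i)$ and $K(j)$, it follows that $K(i) \otimes R = 0$ and $L_{K(j)} R \simeq L_{K(j)} S$. As this localization receives a ring map from $R$, it is $K(i)$-acyclic. This is absurd. For $j < \infty$ it has a ring map to Morava $E$-theory of height $j$, which is not $K(i)$-acyclic, and for $j = \infty$ it is the $p$-complete sphere.
\end{proof}

\begin{example}
\label{ex:split}
The theory $E = H\QQ \times H\FF_p$ is of Adams type. The comodule algebra $A = \FF_p$ is a direct factor of the unit, so its cotangent complex is zero and all of its obstruction groups vanish. By the proof above, $A$ is not the homology of a ring spectrum.
\end{example}

\section{Encoding diagrams in algebras}
\label{sec:encoding}

In this section we reduce the realization of a finite diagram of algebras to the realization of one algebra. Throughout, $K$ is a finite poset with least element $0$.

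\begin{defin}
A \emph{model} of a diagram $B \colon K \to \CAlg(\dcat)$ is a diagram $R \colon K \to \Alg(\dcat)$ together with an isomorphism $E_*R \cong E_*B$ of diagrams of comodule algebras.
\end{defin}

Given a family of maps $f_i \colon B_\infty \to B_i$ in $\CAlg(\dcat)^K$, indexed by a set $\Omega$, we put
\[
\Gl(B_\infty; B_i) = \varinjlim_{T \subseteq \Omega \text{ finite}} \Big( B_\infty \times \prod_{i \in T} B_i \Big),
\]
where the transition maps use $f_i$ on the new factors. This is a diagram under $B_\infty$. Its homology consists of the families $(a_\infty, (a_i)_{i \in \Omega})$ with $a_i = f_i(a_\infty)$ for all but finitely many $i$. Let $e_i$ be the invariant idempotent supported at $i$. The quotient by $1 - e_i$ is $E_*B_i$, and the quotient by all the $e_i$ is $E_*B_\infty$.

\begin{lemma}
\label{lem:arrow}
Let $f \colon B_0 \to B_1$ be a map in $\CAlg(\dcat)^K$. There is a map $B_0 \to \widetilde{B}$ in $\CAlg(\dcat)^K$ with the following property. For every model $R$ of $\widetilde{B}$, there are a model $R_0 \to R_1$ of $f$ and a map $R \to R_0$ such that
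\[
E_*B_0 \to E_*\widetilde{B} \cong E_*R \to E_*R_0 \cong E_*B_0
\]
is the identity.
\end{lemma}

\begin{proof}
By the size of a diagram we mean the total cardinality of its homology. Since $\Alg(\dcat)^K$ is presentable, there is an infinite cardinal $\mu$ such that each of its objects is a directed colimit of objects of size at most $\mu$. Enlarge $\mu$ to bound the sizes of $B_0$ and $B_1$. Let $\Omega$ be a set of cardinality greater than $\mu$, and let $\widetilde{B}$ be obtained by gluing $\Omega$ copies of $f$.

For $C \subseteq \Omega$, let $A_C \subseteq E_*\widetilde{B}$ consist of the families with $a_i = f(a_\infty)$ for all $i \notin C$. If $|C| \leq \mu$, then $A_C$ has at most $\mu$ elements. Conversely, any $\mu$ elements lie in such an $A_C$.

Let $R$ be a model, and write $R = \varinjlim_{\beta \in \Gamma} R_\beta$ with $\Gamma$ directed and each $R_\beta$ of size at most $\mu$. For a directed subset $\Gamma' \subseteq \Gamma$, write $R_{\Gamma'}$ for the colimit over $\Gamma'$. Inductively choose increasing sequences of directed subsets $\Gamma_n \subseteq \Gamma$ and subsets $C_n \subseteq \Omega$, all of cardinality at most $\mu$, such that
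\begin{enumerate}
\item the image of $E_*R_{\Gamma_n}$ in $E_*R$ lies in $A_{C_n}$,
\item the image of $E_*R_{\Gamma_{n+1}}$ contains $A_{C_n}$, and
\item the kernel of $E_*R_{\Gamma_n} \to E_*R$ maps to zero in $E_*R_{\Gamma_{n+1}}$.
\end{enumerate}
Put $R^\flat = \varinjlim R_{\Gamma_n}$ and $C = \bigcup C_n$. Then $R^\flat \to R$ identifies $E_*R^\flat$ with $A_C$. As $|C| \leq \mu$, we can choose $j \in \Omega \setminus C$.

Using Lemma \ref{lem:quotient}, set $R_0 = R/(e_i)_{i \in \Omega}$ and $R_1 = R/(1 - e_j)$. These are models of $B_0$ and $B_1$. The map $R^\flat \to R_0$ induces a map $R^\flat/(e_i)_{i \in C} \to R_0$, which is a homology isomorphism and so an equivalence. The composite $R^\flat \to R \to R_1$ also kills $e_i$ for $i \in C$, so it induces a map $R_0 \to R_1$. On homology, this sends $a_\infty$ to $a_j = f(a_\infty)$, as needed.
\end{proof}

\begin{prop}
\label{prop:encoding}
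Let $B \colon K \to \CAlg(\dcat)$ be a diagram. There is a map $B(0) \to \widetilde{B}$ in $\CAlg(\dcat)$ with the following property. For every model $R$ of $\widetilde{B}$, there are a model $B'$ of $B$ and a map $R \to B'(0)$ such that
\[
E_*B(0) \to E_*\widetilde{B} \cong E_*R \to E_*B'(0) \cong E_*B(0)
\]
is the identity.
\end{prop}

We will say that $\widetilde{B}$ \emph{encodes} $B$.

\begin{proof}
Sending $a$ to $\{b \neq 0 : b \leq a\}$ embeds $K$ fully faithfully in a cube, preserving the least element. After a left Kan extension we may therefore assume that $K = [1]^n$. For $n = 0$ take $\widetilde{B} = B(0)$.

For $n \geq 1$, regard $B$ as a map of $(n-1)$-cubes. Lemma \ref{lem:arrow} replaces it by a single $(n-1)$-cube, which by induction is encoded by an algebra $\widetilde{B}$. A model of $\widetilde{B}$ yields a model of that $(n-1)$-cube, and hence a model of $B$. The required map is the composite of the two maps so obtained.
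\end{proof}

\section{Uniform vanishing}

In this section we show that each of conditions (2) and (4) forces maps of high Adams filtration to vanish on one finite spectrum, in a weak sense.

\begin{defin}
A \emph{test of filtration $d$} is a map $g \colon W \to S$ from a finite connective spectrum which factors through $\iota^{\otimes d} \colon I^{\otimes d} \to S$.

A finite projective spectrum $Q$ \emph{kills} a map $g \colon W \to S$ if there is a morphism $q \colon Q \to V$ in $\dcat$ such that $E_*V \cong E_*$, the map $E_*q$ is surjective, and $g \otimes q \colon W \otimes Q \to V$ is null.
\end{defin}

The object $V$ and the map $q$ are allowed to depend on $g$. The restriction to connective $W$ is needed for the next lemma.

\begin{lemma}
\label{lem:additive}
Let $\bcat$ be a full subcategory of $\dcat$ closed under finite sums, and let $\Phi$ be a functor from $\bcat$ to a stable $\infty$-category which preserves finite sums. Let $f$ be a morphism of $\bcat$ and $g \colon W \to S$ a map from a finite connective spectrum. If $g \otimes f$ is null, then so is $g \otimes \Phi(f)$.
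\end{lemma}

\begin{proof}
Write $f \colon X \to X'$. The $\EE_\infty$-group structure on $\map(X, X')$ is determined by finite sums, so $\Phi$ induces a map of spectra
\[
\tau_{\geq 0} \hom(X, X') \to \hom(\Phi X, \Phi X')
\]
taking $f$ to $\Phi(f)$. The hypothesis says that $W \xrightarrow{g} S \xrightarrow{f} \hom(X, X')$ is null. Since $W$ is connective, this composite is already null in the connective cover, and the claim follows.
\end{proof}

\begin{prop}
\label{prop:forcing}
Assume condition (2) of Theorem \ref{thm:main}, and let $f \colon Y \to \one$ be a morphism of $\dcat$ which is surjective on homology. There is a finite projective spectrum $Q$ which kills every test $g$ such that $g \otimes f$ is null.
\end{prop}

\begin{proof}
\emph{The algebra.} Let $\bcat \subseteq \dcat$ be the full subcategory of finite sums of copies of $Y$ and $\one$, and put $\jcat = \bcat_{Y/}$. This $\infty$-category is essentially small, so there are a poset $\acat$ and a functor $\acat \to \jcat$ which is a localization \cite[Tag 02MD]{Ker}. This functor corresponds to a diagram $U \colon \acat^{\triangleleft} \to \bcat$ whose value at the cone point $0$ is $Y$.

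For a finite subset $T \subseteq \acat$, consider the diagram of trivial square-zero extensions $\one \oplus U$, restricted to $T^\triangleleft$. By Proposition \ref{prop:encoding}, it is encoded by a commutative algebra $\widetilde{B}_T$ under $\one \oplus Y$. Gluing over all $T$, we set
\[
B = \Gl(\one \oplus Y; \widetilde{B}_T).
\]
The comodule algebra $E_*B$ is unobstructed, so by assumption $E_*B \cong E_*R$ for an $\EE_1$-ring spectrum $R$.

Choose $x \in E_0 Y$ with $f(x) = 1$, and regard it as an element of $E_0 R$. Because $R$ is a spectrum, there is a map $Q \to R$ from a finite projective spectrum whose image in homology contains $x$. We will show that $Q$ has the required property.

\emph{The finite diagrams.} For each $T$, the quotient $F(R)/(1 - e_T)$ is a model of $\widetilde{B}_T$. It thus maps to the initial vertex of a model of the restriction of $\one \oplus U$ to $T^\triangleleft$. Taking the cofibre of the unit at each vertex of that model, we obtain a diagram $X_T \colon T^\triangleleft \to \dcat$ with
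\[
E_*X_T \cong E_*U|_{T^\triangleleft}.
\]
We also obtain a map $Q \to X_T(0)$, whose image in $E_*X_T(0) \cong E_*Y$ contains $x$.

\emph{Passage to a reduced power.} Consider the filtered colimit
\[
\dcat^* = \varinjlim_{T_0} \prod_{T \supseteq T_0} \dcat,
\]
where $T_0$ and $T$ run over the finite subsets of $\acat$. This is a stable $\infty$-category, in which tensoring with a finite spectrum is computed coordinatewise. A morphism in it is null, or is an equivalence, exactly when this is so in all sufficiently large coordinates. Homology defines a conservative functor $E_*$ from $\dcat^*$ to the corresponding reduced power of the category of comodules. We regard objects and comodules as constant families.

The restrictions of the $X_T$ to $T_0^\triangleleft$, for $T \supseteq T_0$, are compatible as $T_0$ grows. They therefore define a functor $X \colon \acat^\triangleleft \to \dcat^*$ with $E_*X \cong E_*U$. Any morphism of $\acat$ which becomes invertible in $\jcat$ is sent by $X$ to a homology isomorphism, and so to an equivalence. Hence $X$ descends to a functor $X \colon \jcat \to \dcat^*$, with
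\[
E_*X(Y \to Z) \cong E_*Z
\]
naturally. We abbreviate $X(Y \to Z)$ to $X(Z)$, and give $Y$ the identity as its structure map. The maps $Q \to X_T(0)$ yield a map $Q \to X(Y)$ whose image in homology contains $x$ in each large coordinate.

\emph{The additive functor.} For $Z \in \bcat$, regard $Y \oplus Z$ as an object of $\jcat$ through the first inclusion, and put
\[
\Phi(Z) = \fib\big(X(Y \oplus Z) \to X(Y)\big),
\]
using the projection. Then $E_*\Phi(Z) \cong E_*Z$ naturally in $Z$, so that $\Phi \colon \bcat \to \dcat^*$ preserves finite sums. The fold map $Y \oplus Y \to Y$ is a morphism of $\jcat$. The resulting composite $\Phi(Y) \to X(Y \oplus Y) \to X(Y)$ induces the identity of $E_*Y$, and so is an equivalence. We define
\[
q \colon Q \longrightarrow X(Y) \simeq \Phi(Y) \xrightarrow{\ \Phi(f)\ } \Phi(\one).
\]
In each large coordinate, $\Phi(\one)$ has homology $E_*$, and $q$ is surjective on homology because $f(x) = 1$.

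If $g$ is a test with $g \otimes f$ null, then $g \otimes \Phi(f)$ is null by Lemma \ref{lem:additive}, and hence so is $g \otimes q$. Any sufficiently large coordinate of $q$ then shows that $Q$ kills $g$.
\end{proof}

\begin{thm}
\label{thm:uniform}
Assume condition (2) or condition (4) of Theorem \ref{thm:main}. Then there are a finite projective spectrum $Q$ and an integer $d \geq 1$ such that $Q$ kills every test of filtration $d$.
\end{thm}

\begin{proof}
Suppose not. Up to equivalence there are countably many finite spectra, so we can list the finite projective ones as $Q_1, Q_2, \ldots$. For each $n$, choose a test $g_n \colon W_n \to S$ of filtration $n$ which is not killed by $Q_n$.

The dual map $z_n \colon S \to W_n^\vee$ factors through $\iota^{\otimes n} \otimes W_n^\vee$, a composite of $n$ ghosts. By Lemma \ref{lem:ghosts}, there is a ghost $z \colon \one \to \bigoplus_n W_n^\vee$ in $\dcat$ with components $z_n$. Let $f \colon Y \to \one$ be its fibre. Then $f$ is surjective on homology, and each $z_n \circ f$ is null, which says that $g_n \otimes f$ is null.

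We claim that one finite projective $Q$ kills all of the $g_n$. Under (2), this is Proposition \ref{prop:forcing}. Under (4), the functor $F$ is fully faithful on $\Sp_E$, so $Y \simeq FY_0$ for a spectrum $Y_0$. Choose $Q \to Y_0$ whose image in homology contains a lift of $1$, and let $q$ be its composite with $f$.

The claim is contradictory, since $Q \simeq Q_n$ for some $n$.
\end{proof}

\section{Local descendability}
\label{sec:descendability}

In this section we complete the proof of the main theorem. We first remove the dependence of $q$ on the test, and then the connectivity restriction on tests.

Symmetric groups act on tensor powers of graded modules with the Koszul sign rule.

\begin{lemma}
\label{lem:smith}
Let $p$ be a prime such that $(E_*)_{(p)}$ is non-zero and has no invariant idempotents other than $0$ and $1$. Let $Q$ be a finite projective spectrum for which there is a surjection of comodules $E_*Q \to E_*$. There are integers $k, N \geq 1$ with $p \nmid N$ and an idempotent $\epsilon \in \ZZ[1/N][\Sigma_k]$ such that
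\begin{enumerate}
\item $\epsilon (E_*Q)^{\otimes k}[1/N]$ is faithfully flat over $E_*[1/N]$, and
\item $\epsilon M^{\otimes k}[1/N] = 0$ whenever $M$ is the kernel of a surjection of comodules $E_*Q \to E_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first note that a comodule which is finitely generated projective over $(E_*)_{(p)}$ is either zero or faithfully flat. Indeed, its trace ideal is generated by an idempotent $e$ of degree zero. This ideal is the image of the evaluation map, and so is a subcomodule. Thus $\eta_L(e)$ and $\eta_R(e)$ divide each other, which means that $e$ is invariant.

Choose a homogeneous prime of $(E_*)_{(p)}$, with graded residue field $\kappa$. Write $\kappa \otimes E_*Q \cong \kappa \otimes_\ZZ L$, where $L = \ZZ \oplus L'$ is a graded free abelian group with $a \geq 1$ even and $b$ odd generators. For any $M$ as in (2), we have $\kappa \otimes M \cong \kappa \otimes_\ZZ L'$.

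Put $r = a + \lfloor b/(p-1) \rfloor$, and let $\lambda$ be the partition with parts $\lambda_i = (p-1)(r+1-i)$ for $1 \leq i \leq r$. Then
\[
\lambda_{a+1} \leq b < \lambda_a.
\]
Consider the box in the row of length $i(p-1)$ and in column $(j-1)(p-1) + s$, where $1 \leq j \leq i$ and $1 \leq s \leq p-1$. Its hook length is $(i-j+1)p - s$, which is prime to $p$. The Young symmetrizer of $\lambda$, divided by the product of the hook lengths, is therefore an idempotent $\epsilon \in \ZZ_{(p)}[\Sigma_k]$, where $k = |\lambda|$.

The hook theorem \cite{BR}, \cite[1.9]{Del} states that if $V$ is a rational graded vector space with $u$ even and $v$ odd generators, then $\epsilon V^{\otimes k} \neq 0$ exactly when $\lambda_{u+1} \leq v$. Hence the free $\ZZ_{(p)}$-module $\epsilon L_{(p)}^{\otimes k}$ is non-zero, while $\epsilon (L'_{(p)})^{\otimes k} = 0$. Tensoring with $\kappa$ and using the first paragraph, we see that $\epsilon (E_*Q)_{(p)}^{\otimes k}$ is faithfully flat and that $\epsilon M_{(p)}^{\otimes k} = 0$.

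All of the modules involved are finitely generated projective, so both statements hold after inverting some integer $N$ prime to $p$. The same $N$ works for every $M$. Indeed, the vanishing can be checked on graded residue fields, and over each of these the isomorphism type of $M$ is determined by that of $E_*Q$.
\end{proof}

\begin{lemma}
\label{lem:power}
In the situation of Lemma \ref{lem:smith}, let $P$ be the summand of the spectrum $Q^{\otimes k}[1/N]$ cut out by $\epsilon$. If $Q$ kills $g \colon W \to S$, then $g^{\otimes k} \otimes P$ is null in $\dcat$.
\end{lemma}

\begin{proof}
Let $q \colon Q \to V$ be as in the definition, with fibre $j \colon C \to Q$. Since $q \circ (g \otimes Q)$ is null, $g \otimes Q$ factors through $j$. Hence $g^{\otimes k} \otimes Q^{\otimes k}$ factors through $j^{\otimes k}$.

The comodule $E_*C$ is the kernel of $E_*q$, and it is projective over $E_*$. By Lemmas \ref{lem:kunneth} and \ref{lem:smith}, the summand of $C^{\otimes k}[1/N]$ cut out by $\epsilon$ has zero homology, and so is zero. Thus $\epsilon \circ j^{\otimes k} = j^{\otimes k} \circ \epsilon$ is null after inverting $N$. It follows that $\epsilon \circ (g^{\otimes k} \otimes Q^{\otimes k}[1/N])$ is null, and restricting to $W^{\otimes k} \otimes P$ gives the claim.
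\end{proof}

Fix $d \geq 1$, and let $J = \tau_{\geq 0}(I^{\otimes d})$, with its map to $S$.

\begin{lemma}
\label{lem:connective}
Let $\Lambda$ be an $E$-local ring spectrum such that $\hom(H\FF_\ell, \Lambda) = 0$ for all primes $\ell$. If $J^{\otimes n} \to S \to \Lambda$ is null, then so is $I^{\otimes (dn+1)} \to S \to \Lambda$. In particular, $\Lambda$ is then $E$-nilpotent.
\end{lemma}

\begin{proof}
The cofibre of $J \to I^{\otimes d}$ is bounded above, so it lies in the localizing subcategory generated by $H\ZZ$. This subcategory is a tensor ideal, so it also contains the cofibre $Z$ of $J^{\otimes n} \to I^{\otimes dn}$. By hypothesis, $I^{\otimes dn} \to \Lambda$ factors through $Z$. The fibre of $Z \to Z_\QQ$ is in the localizing subcategory generated by the $H\FF_\ell$, so the map factors further through $Z_\QQ$.

If $E_\QQ = 0$, then $Z_\QQ$ is $E$-acyclic and $Z_\QQ \to \Lambda$ is null. Otherwise $S_\QQ \to E_\QQ$ is split injective, so that $\iota \otimes Z_\QQ$ is null. In both cases $I \otimes I^{\otimes dn} \to \Lambda$ is null. Using the multiplication of $\Lambda$, we deduce that $\iota^{\otimes(dn+1)} \otimes \Lambda$ is null.
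\end{proof}

\begin{prop}
\label{prop:nilpotent}
Let $P$ be a retract of $P'[1/N]$ for a finite spectrum $P'$, and let $k \geq 1$. Suppose that $g^{\otimes k} \otimes P$ is null in $\dcat$ for every test $g$ of filtration $d$. Then $L_E P$ is $E$-nilpotent.
\end{prop}

\begin{proof}
Let $\Lambda_0 = \hom(P, P)$, which is the tensor product of $P$ with its dual in $\Sp[1/N]$. Consider the $E$-local ring spectrum $\Lambda = GF\Lambda_0$. By adjunction, the hypothesis implies that $W^{\otimes k} \to S \to \Lambda$ is null for every test $W \to S$ of filtration $d$.

Write $J$ as a filtered colimit of finite connective spectra $W_\beta$. Each $W_\beta \to S$ is a test, and $J^{\otimes k} \simeq \varinjlim W_\beta^{\otimes k}$. Hence $\phi \colon J^{\otimes k} \to \Lambda$ is phantom. The map $\phi \otimes \phi$ is a composite of two phantom maps, and so is null. Composing with the multiplication, we find that
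\begin{equation}
\label{eq:null}
J^{\otimes 2k} \to S \to \Lambda \quad \text{is null.}
\end{equation}

We claim that $\hom(H\FF_\ell, \Lambda) = 0$ for every prime $\ell$. We use the theorem of Lin and Margolis that $\hom(H\FF_\ell, X) = 0$ for every finite spectrum $X$ \cite{Lin, Mar}. If $H\FF_\ell$ is $E$-acyclic, the claim holds because $\Lambda$ is $E$-local.

Otherwise, $H\FF_\ell$ is a retract of $E \otimes H\FF_\ell$, so it is $E$-nilpotent. The completion $\Lambda_\ell = (\Lambda_0)^\wedge_\ell$ is then the limit of the $E$-nilpotent spectra $\tau_{\leq n}(\Lambda_0/\ell^n)$. It is thus $E$-local, and by Lemma \ref{lem:adjunction} the map $\Lambda_0 \to \Lambda_\ell$ factors through $\Lambda$. Consequently, \eqref{eq:null} holds with $\Lambda_\ell$ in place of $\Lambda$.

Since $\Lambda_\ell$ is a retract of the $\ell$-completion of a finite spectrum, $\hom(H\FF_{\ell'}, \Lambda_\ell) = 0$ for all primes $\ell'$. Lemma \ref{lem:connective} now shows that $\Lambda_\ell$ is $E$-nilpotent, and hence so is the finite spectrum $\Lambda_0/\ell \simeq \Lambda_\ell/\ell$. By Lemma \ref{lem:adjunction}, $\Lambda/\ell \simeq \Lambda_0/\ell$, so that $\hom(H\FF_\ell, \Lambda)/\ell = 0$. As $\ell$ acts by zero on $\hom(H\FF_\ell, \Lambda)$, the claim follows.

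We may now apply Lemma \ref{lem:connective} to $\Lambda$ itself. By adjunction, $I^{\otimes m} \to \one \to \Lambda_0$ is null in $\dcat$ for some $m$. Since $P$ is a $\Lambda_0$-module, $\iota^{\otimes m} \otimes P$ is null in $\dcat$, and we conclude by Lemma \ref{lem:adjunction}.
\end{proof}

\begin{thm}
\label{thm:converse}
If condition (2) or condition (4) of Theorem \ref{thm:main} holds, then $E$ is locally descendable. If moreover $E_\QQ \neq 0$, then $L_E S$ is $E$-nilpotent.
\end{thm}

\begin{proof}
Let $\mathcal{N}$ be the class of spectra $X$ for which $L_E X$ is $E$-nilpotent. By Lemma \ref{lem:adjunction}, this is a thick tensor ideal. Choose $Q$ and $d$ as in Theorem \ref{thm:uniform}. Since $Q$ kills the zero test, $E_*Q$ surjects onto $E_*$.

Let $p$ be a prime with $E_{(p)} \neq 0$. By Proposition \ref{prop:connected}, Lemma \ref{lem:smith} applies. Together with Lemma \ref{lem:power} and Proposition \ref{prop:nilpotent}, it gives an integer $N_p$ prime to $p$ and a spectrum $P_p \in \mathcal{N}$ with two properties. It is a retract of a finite spectrum with $N_p$ inverted, and $E_*P_p$ is faithfully flat over $E_*[1/N_p]$.

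Suppose that $E_\QQ \neq 0$. Then $P_p$ is defined for every $p$, and it is a compact object of $\Sp[1/N_p]$ with non-zero rational homology. By the thick subcategory theorem \cite[Theorem 7]{HS}, \cite[\S 9]{Bal}, it generates all compact objects, so $S[1/N_p] \in \mathcal{N}$. Finitely many of the $N_p$ generate the unit ideal of $\ZZ$. By Mayer-Vietoris, $S$ is a finite limit of tensor products of the corresponding $S[1/N_p]$. Hence $S \in \mathcal{N}$.

Suppose that $E_\QQ = 0$. Then $E$ is the product of finitely many non-zero $E_{(p)}$, and $p$ is nilpotent in each $(E_*)_{(p)}$. The sum $P = \bigoplus_p P_p/p$ over these primes is finite and lies in $\mathcal{N}$. If $E_*(P \otimes X) = 0$, then faithful flatness gives $E_*(X/p) = 0$ for each of these $p$. Thus $p$ acts both invertibly and nilpotently on $(E_*X)_{(p)}$, and so $E_*X = 0$. Therefore $E \otimes P$ is Bousfield equivalent to $E$.
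\end{proof}

Theorems \ref{thm:convergence} and \ref{thm:converse} together prove Theorem \ref{thm:main}.

\section{Examples}

In this section we check the criterion for the standard homology theories. The positive cases rest on the theorem of Hopkins and Ravenel that $L_n S$ is $E(n)$-nilpotent \cite[Chapter 8]{Rav}, \cite[5.3]{HSa}. Recall that a non-zero $p$-local Landweber exact theory has height $n$ if $E_*/I_n \neq 0$ and $E_*/I_{n+1} = 0$, and infinite height if there is no such $n$.

\begin{thm}
\label{thm:examples}
\begin{enumerate}
\item A $p$-local Landweber exact theory of finite height is locally descendable.
\item For $p$ odd and $0 < n < \infty$, the theory $K(n)$ is locally descendable.
\item If $E$ is complex orientable and $H\FF_p \otimes E \neq 0$ for some prime $p$, then $E$ is not locally descendable. This applies to $H\FF_p$, to $MU$, and to every $p$-local Landweber exact theory of infinite height, such as $BP$.
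\end{enumerate}
\end{thm}

\begin{proof}
If $E$ is Landweber exact of height $n$, then $L_E = L_n$ and $E(n)_*E$ is faithfully flat over $E(n)_*$ \cite{HSt, Nau}. Thus $E(n)_*X \to (E(n) \otimes E)_*X$ is injective for every $X$, which means that $E(n) \otimes \iota$ is phantom. Then $E(n) \otimes \iota^{\otimes 2}$ is null, so $E(n)$ is $E$-nilpotent. Hence $L_n S$ is $E$-nilpotent, and we can take $P = S$.

For (2), let $P$ be a finite spectrum of type $n$. Then $K(n) \otimes P$ is Bousfield equivalent to $K(n)$, and $L_{K(n)} P \simeq L_n S \otimes P$ lies in the thick tensor ideal generated by $E(n) \otimes P$. The latter is an $E(n)$-module whose homotopy is finitely generated and $I_n$-power torsion, so it is in the thick subcategory generated by $K(n)$.

For (3), suppose that $P$ witnesses local descendability. Then $H\FF_p \otimes P \neq 0$, so $P/p \neq 0$. This spectrum is $H\FF_p$-local, hence $E$-local, and so it is $E$-nilpotent. Since $E$ is a retract of $MU \otimes E$, it is also $MU$-nilpotent. The Brown-Comenetz dual of the $p$-local sphere is $MU$-acyclic, but its tensor product with a non-zero finite $p$-local spectrum is non-zero \cite[\S 7]{HP}. This is a contradiction. Finally, a Landweber exact theory of infinite height has $E_*/I_\infty \neq 0$, so that $H\FF_p \otimes E \neq 0$.
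\end{proof}

\begin{cor}
For each of $E = H\FF_p$, $BP$ and $MU$, there is a commutative algebra in $E_*E$-comodules which admits a compatible sequence of potential $n$-stages for an $\EE_\infty$-algebra, for all $n$, and which is not the homology of any $\EE_1$-ring spectrum.
\end{cor}

\end{document}
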